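\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathbb J}
\newcommand{\X}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\sB}{\mathsf B}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\begin{document}

\title{Hall and electron magnetohydrodynamics without resistivity:\\ Generic nonexistence and a Diophantine criterion for wellposedness}
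\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that local solvability of the Hall and electron MHD equations without resistivity on $\T^3$ is governed by the dynamics of the magnetic field lines. For every finite $s>\frac72$, a generic divergence-free field in $H^s$ has no local $H^s$ solution, so the Cauchy problem is wellposed on no open subset of $H^s$. If the mean field $\bar B$ is fixed, then all smooth data near $\bar B$ have a local solution if and only if $\bar B$ is Diophantine. Near the field $e_3$ on $\T^3$, and among all decaying fields on $\R^3$, generic smooth data do not even have a solution with Lipschitz current. No symmetry or vanishing of the field is assumed. The proofs rest on a condition of Takeuchi--Mizohata type along field lines, which we show to be necessary for Sobolev wellposedness and, in a differentiable form, sufficient for $C^\infty$ wellposedness.
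\end{abstract}

\section{Introduction}

\subsection{Hall and electron MHD as degenerate dispersive equations}
We consider the incompressible Hall-MHD system without resistivity,
\begin{equation}\label{eq:hall}
\begin{gathered}
\rd_t u+u\cdot\nb u+\nb p-\nu\Delta u=B\cdot\nb B,\qquad \rd_tB+[V,B]=0,\\
V=u-\nb\times B,\qquad \nb\cdot u=\nb\cdot B=0.
\end{gathered}
\end{equation}
Here $\nu\ge0$ is fixed and $[V,B]=V\cdot\nb B-B\cdot\nb V=\nb\times(B\times V)$. Setting $u\equiv0$ and discarding the first equation gives electron MHD,
\begin{equation}\label{eq:emhd}
\rd_tB+\nb\times((\nb\times B)\times B)=0,\qquad\nb\cdot B=0.
\end{equation}
Every statement below holds for both systems. We write the proofs for \eqref{eq:hall}; for \eqref{eq:emhd} one deletes all terms containing the velocity. The domain is $\T^3=(\R/2\pi\Z)^3$ unless $\R^3$ is named.

Jeong and Oh \cite{JO2} explained the illposedness of degenerate dispersive equations in one dimension by two effects: growth of the frequency along bicharacteristics, and failure of the Takeuchi--Mizohata condition \cite{Ta,Mz}. Their method originates in the study of \eqref{eq:hall} and \eqref{eq:emhd}, which are quasilinear dispersive systems with principal symbols $\pm(B\cdot\xi)|\xi|$. For these systems they proved illposedness near symmetric fields that vanish on a surface \cite{JO1,JO4}. They also proved wellposedness of \eqref{eq:emhd} for nontrapping perturbations of a uniform field on $\R^3$ \cite{JO3}.

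These results leave two basic questions. Does a typical magnetic field launch a solution? And does a uniform background field restore wellposedness in a periodic box, where all rays are trapped and there is no local smoothing? We answer both.

\subsection{Main results}
For $s\le\infty$ let $\X^s$ be the space of divergence-free $H^s$ vector fields. On $\T^3$ the mean of $B$ is conserved, and $\X^s_{\bar B}$ denotes the fields with mean $\bar B\in\R^3$. All these are Baire spaces. A \emph{strong solution} on $[0,T]$ is a weak solution $(u,B)\in C([0,T];L^2)$ for which
\begin{equation}\label{eq:strong}
\sup_{0\le t\le T}\big(\nrm{u(t)}_{H^1\cap W^{1,\infty}}+\nrm{B(t)}_{H^2\cap W^{2,\infty}}\big)<\infty.
\end{equation}
This class contains the solutions in $L^\infty_t(H^{s-1}\times H^s)$ for $s>\frac72$, and uniqueness holds in it (Lemma~\ref{lem:diff}).

We call $\bar B$ \emph{rational} if it is a nonzero multiple of a nonzero integer vector. We call it \emph{Diophantine} if there are $c,d>0$ with $|k\cdot\bar B|\ge c|k|^{-d}$ for all $k\in\Z^3\setminus\{0\}$.

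\subsubsection{Generic data and data near a uniform field}

\begin{theorem}[Generic nonexistence]\label{thm:generic}
Let $\frac72<s<\infty$ and $u_0\in\X^{s-1}$. The set of $B_0\in\X^s$ for which $(u_0,B_0)$ has a solution in $L^\infty([0,T];H^{s-1}\times H^s)$ for some $T>0$ is meager in $\X^s$. The same holds in $\X^s_{\bar B}$ for every rational $\bar B$.
\end{theorem}

\begin{theorem}[Diophantine criterion]\label{thm:dioph}
Let $\bar B\in\R^3$.
\begin{enumerate}
\item If $\bar B$ is Diophantine, there is a neighborhood $\mathcal U$ of $\bar B$ in $\X^\infty_{\bar B}$ such that each $(u_0,B_0)\in\X^\infty\times\mathcal U$ has a unique smooth local solution. The time of existence is locally uniform, and the solution depends continuously on the data in $C^\infty$.
\item If $\bar B$ is not Diophantine, then every neighborhood of $\bar B$ in $\X^\infty_{\bar B}$ contains a nonempty open set $\mathcal V$ with the following property. For each $u_0\in\X^\infty$, the set of $B_0\in\mathcal V$ for which a strong solution exists on some time interval is meager. If $\bar B$ is rational, $\mathcal V$ can be taken to be a neighborhood of $\bar B$.
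\end{enumerate}
\end{theorem}

So the first alternative holds for Lebesgue almost every $\bar B$, while the second holds for a residual set of $\bar B$, and in its strongest form for $\bar B=e_3$.

\subsubsection{Conditions on the field lines}
Both theorems come from criteria that apply to large data. Consider field lines $\gamma$ of $B_0$ carrying a covector $\xi$ orthogonal to the field:
\begin{equation}\label{eq:flow}
\dot\gamma=B_0(\gamma)\neq0,\qquad\dot\xi_i=-\rd_iB_0^j(\gamma)\,\xi_j,\qquad B_0(\gamma)\cdot\xi=0,\qquad\xi\ne0.
\end{equation}
We say that $B_0$ has \emph{bounded shear} if there is $K$ such that all solutions of \eqref{eq:flow} satisfy $|\xi(\sigma_1)|\le K|\xi(\sigma_0)|$ for all $\sigma_0,\sigma_1\in\R$. Equivalently,
\begin{equation}\label{eq:TM}
\sup_{\gamma,\,\xi,\,\sigma_0,\,\sigma_1}\Big|\int_{\sigma_0}^{\sigma_1}\rd_iB_0^j(\gamma)\frac{\xi_i\xi_j}{|\xi|^2}\,\ud\sigma\Big|<\infty.
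\end{equation}
This is our analogue of the Takeuchi--Mizohata condition.

With $u_0$ fixed, let $\cS_N$ be the set of $B_0$ that have a strong solution on $[0,\frac1N]$ whose norm \eqref{eq:strong} is at most $N$. Define $\cS^s_N$ in the same way using the norm of $L^\infty_t(H^{s-1}\times H^s)$.

\begin{theorem}[Necessity of bounded shear]\label{thm:nec}
Let $\frac72<s<\infty$. If $\cS_N^s$ contains a neighborhood in $\X^s_{\bar B}$ of a smooth field $B_0$, then $B_0$ has bounded shear.
\end{theorem}

For a contravariant $2$-tensor $G$ we write $(\cL_BG)^{ij}=B\cdot\nb G^{ij}-G^{lj}\rd_lB^i-G^{il}\rd_lB^j$.

\begin{theorem}[Wellposedness under an invariant transverse metric]\label{thm:suff}
Let $u_0,B_0\in\X^\infty$. Suppose that a symmetric positive definite tensor $G_0\in C^1$ and a vector field $Y_0\in C^1$ satisfy
\begin{equation}\label{eq:G}
\cL_{B_0}G_0=B_0\otimes Y_0+Y_0\otimes B_0.
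\end{equation}
Let $\Lambda$ be an upper bound for $\nrm{(u_0,B_0)}_{H^{12}}$, $\nrm{G_0}_{C^1}$, $\nrm{G_0^{-1}}_{C^0}$ and $\nrm{Y_0}_{C^1}$. Then there is a smooth solution on $[0,T]$ with $T=T(\Lambda,\nu)>0$. For $m\ge6$ its $L^\infty_tH^m$ norm is bounded in terms of $m,\nu,\Lambda$ and $\nrm{(u_0,B_0)}_{H^{2m}}$. It is the limit in $C^\infty([0,T]\times\T^3)$ of the resistive solutions with the same data as the resistivity tends to zero.
\end{theorem}

By \eqref{eq:G}, the quantity $G_0(\xi,\xi)$ is constant along \eqref{eq:flow}. Thus \eqref{eq:G} is a differentiable form of \eqref{eq:TM}. Our last criterion shows that shear can cost infinitely many derivatives. A closed field line is \emph{elliptic} if the eigenvalues of its linearized return map are not real, and \emph{nonhyperbolic} if they lie on the unit circle.

\begin{theorem}[Nonexistence for smooth data]\label{thm:smooth}
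Let $\X$ be one of $\X^\infty(\T^3)$, $\X^\infty_{\bar B}(\T^3)$, $\X^\infty(\R^3)$, and let $\mathcal O\subset\X$ be the open set of fields with an elliptic closed field line. For each $u_0\in\X^\infty$, the set of $B_0\in\mathcal O$ that have a strong solution on some time interval is meager. On $\R^3$ the set $\mathcal O$ is dense.
\end{theorem}

\begin{remark}[Comparison with earlier illposedness results]
In \cite{JO1,JO4}, nonexistence in $H^s$ is proved for specially constructed $H^s$ data, built from translation invariant or axisymmetric fields that vanish on surfaces. For solutions independent of $x^3$, adding $e_3$ to $B$ does not change the equations, so the periodic examples of \cite{JO1} also give particular bad data near $e_3$. Norm inflation within symmetry classes is studied further in \cite{YZ,Zh}. Our nonexistence statements are generic and need neither symmetry nor zeros. In Theorem~\ref{thm:smooth} the data are $C^\infty$, while the excluded solutions have only the regularity \eqref{eq:strong}.
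\end{remark}

\begin{remark}[Comparison with earlier wellposedness results]
The proof in \cite{JO3}, where an extension to \eqref{eq:hall} is also announced, uses local smoothing and needs all bicharacteristics to escape to infinity. It works at low regularity and loses no derivatives, but it cannot be used on $\T^3$. With resistivity, local wellposedness holds for all data \cite{CDL}. Diophantine background fields are familiar from the stability theory of partially dissipative MHD \cite{CZZ}, where they produce decay in time. Here the same condition decides whether local solutions exist.
\end{remark}

\begin{remark}[What is not proved]
Theorem~\ref{thm:suff} loses derivatives, so it is not an exact converse of Theorem~\ref{thm:nec}. We also do not know whether Theorem~\ref{thm:generic} holds on $\T^3$ for $s=\infty$. By Theorem~\ref{thm:smooth}, this would follow from the $C^\infty$ density of $\mathcal O$.
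\end{remark}

\subsection{Key mechanism: magnetic shear}
On the set $B\cdot\xi=0$, the bicharacteristics of $P=(B\cdot\xi)|\xi|$ are the curves \eqref{eq:flow}, traversed with speed $|\xi|$. A wave of high frequency covers any fixed piece of a field line almost instantly. If \eqref{eq:TM} fails, its frequency is therefore multiplied by an arbitrarily large factor in an arbitrarily short time.

The effect is strongest when $B=\Omega(r)\cdot\rd_\theta$ on a family of nested tori and the direction of $\Omega$ varies with $r$. On the mode $e^{ik\cdot\theta}$, near a torus with $k\cdot\Omega(r_k)=0$, the symbol behaves like $|k|(r-r_k)|\xi_r|$. In the terminology of \cite{JO2} this is a critically degenerate symbol, although $B$ does not vanish. Waves collapse onto the resonant torus at the rate $e^{-c|k|t}$.

If instead \eqref{eq:G} holds, then $\{P,G(\xi,\xi)\}=O(|P||\xi|)$. Since $P$ is conserved, the weight $G(\xi,\xi)+P^2$ grows at most exponentially along \emph{all} bicharacteristics, at a rate independent of the frequency. As $P$ is the time frequency, this suggests an energy in which a time derivative counts as one spatial derivative.

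Arithmetic enters through KAM theory. Divergence-free perturbations of a Diophantine $\bar B$ with the same mean are conjugate to $\bar B$, so they satisfy \eqref{eq:G}. For any other $\bar B$, arbitrarily small perturbations create sheared tori.

\subsection{Discussion of the proof}
For illposedness we use the energy and duality method of \cite{JO1,JO2}, which tests the difference of two hypothetical solutions against a wave packet. The changes of variables that reduce the packet to one with constant speed are modeled on those papers. Two further ideas remove the need for symmetry. First, in coordinates moving with $V$ the background field is stationary. The unknown background solution then enters the adjoint equation only through an undifferentiated metric, which can be frozen at $t=0$. Second, in a thin layer around a resonant torus this metric can be averaged over the torus.

For wellposedness we transport $G_0$ by $V$ and use it to contract space-time derivatives. It takes the place of the scalar weight in the modified energy of \cite{JO2}. The remaining terms of top order contain a derivative along $B$, and the equation converts them into time derivatives.

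\subsection{Organization of the paper}
Section~\ref{sec:ill} contains the wave packet arguments and the proof of Theorem~\ref{thm:nec}. Theorem~\ref{thm:suff} is proved in Section~\ref{sec:well}. In Section~\ref{sec:dyn} we study the field lines and deduce Theorems~\ref{thm:generic}, \ref{thm:dioph} and~\ref{thm:smooth}.

\section{Illposedness from magnetic shear}\label{sec:ill}
We set up the duality argument in Sections~\ref{ss:dual} and~\ref{ss:tools}. We apply it to a piece of a field line in Section~\ref{ss:nec}, and to sheared tori in Section~\ref{ss:shell}. Except in Section~\ref{ss:nec}, the domain $M$ may be $\T^3$ or $\R^3$. From now on $\nrm{\cdot}$ is the $L^2$ norm, and the dot product of complex vectors is bilinear.

\subsection{Generalized energy estimate}\label{ss:dual}
Let $(u,B)$ and $(u',B')$ be strong solutions on $[0,T]$, $T\le1$, with norms at most $N$. Put $w=u'-u$, $b=B'-B$ and $v=V'-V=w-\nb\times b$. Then
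\begin{equation}\label{eq:diff}
\begin{gathered}
\rd_tb+[V,b]+[v,B]+[v,b]=0,\\
\rd_tw+u'\cdot\nb w+w\cdot\nb u+\nb q-\nu\Delta w=B\cdot\nb b+b\cdot\nb B'.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:diff}
We have $\nrm{(w,b)(t)}\le e^{CNt}\nrm{(w,b)(0)}$. The sets $\cS_N$ and $\cS_N^s$ are closed under $L^2$ convergence.
\end{lemma}
\begin{proof}
Test \eqref{eq:diff} with $(b,w)$. The Hall term disappears, because
\[
\int b\cdot[\nb\times b,B]=\int(\nb\times b)\cdot\big(B\times(\nb\times b)\big)=0.
\]
The integrals of $b\cdot(B\cdot\nb w)$ and $w\cdot(B\cdot\nb b)$ cancel, the transport terms vanish, and the viscous term has a good sign. The rest is $O(N\nrm{(w,b)}^2)$. Hence a convergent sequence of data in $\cS_N$ or $\cS_N^s$ gives solutions converging in $C_tL^2$, and by interpolation the magnetic fields converge in $L^\infty_tH^1$. The limit is a solution obeying the same bound.
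\end{proof}

Let $B_0$ be smooth. Let $\cD=(-a,a)\times\Sigma$, with coordinates $(r,\theta_1,\theta_2)$, where $\Sigma$ is $\T^2$ or a bounded open rectangle. We write vectors on $\cD$ as (normal part, tangential part), and all vector calculus on $\cD$ is Euclidean in these coordinates. A \emph{flux chart} is a map $\Psi:\cD\to M$, smooth up to the boundary but not necessarily injective, such that
\[
\det\nb\Psi=1,\qquad\Psi^*B_0=\sB:=(0,\Omega(r))
\]
for some $\R^2$-valued $\Omega$. Let $g_0=(\nb\Psi)^\top\nb\Psi$, and define
\[
\mathcal P\beta=\rd_t\beta+g_0[\sB,\nb\times\beta].
\]
Let $\Phi_t$ be the flow of $V$, which is bi-Lipschitz and preserves volume. Put $X=\Phi_t\circ\Psi$ and $A=\nb X$. For a vector field $F$ on $M$ let $\hat F=A^{-1}(F\circ X)$. Since $\Psi$ has bounded multiplicity, $\nrm{\hat F}\lesssim\nrm F$.

\begin{proposition}\label{prop:dual}
Suppose the two solutions have data $(u_0,B_0)$ and $(u_0,B_0+b_0)$. Then $\nb\cdot\hat b=0$ and $\nrm{\hat b(t)}\le C\nrm{b_0}$. For every smooth $\beta(t)$ with compact support in $\cD$,
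\begin{equation}\label{eq:dual}
\Big|\frac{\ud}{\ud t}\int\hat b\cdot\beta-\int\hat b\cdot\mathcal P\beta\Big|\le C\nrm{b_0}\Big(\nrm\beta+\nrm{\sB\cdot\nb\beta}+t\nrm{[\sB,\nb\times\beta]}\Big).
\end{equation}
The constant depends only on $N$, $B_0$ and $\Psi$.
\end{proposition}
\begin{proof}
We have $\rd_tA=(\nb V\circ X)A$ and $\det A=1$. So $g=A^\top A$ satisfies $\nrm{g-g_0}_{L^\infty}\le Ct$, and $\rd_t\hat F=(\rd_tF+[V,F])^\wedge$ whenever $F$ is Lipschitz in $(t,x)$. This applies to $B$ and $b$; in particular $\hat B=\sB$ at all times. Pullback by a locally bi-Lipschitz map commutes with the exterior derivative. Thus for Lipschitz $F,F'$,
\[
\nb\cdot\hat F=(\nb\cdot F)\circ X,\qquad(\nb\times F)^\wedge=\nb\times(g\hat F),\qquad g\,(F\times F')^\wedge=\hat F\times\hat F'
\]
as distributions. With Lemma~\ref{lem:diff} this gives the first two claims, and \eqref{eq:diff} becomes
\[
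\rd_t\hat b+\nb\times(\sB\times\hat v)=-[v,b]^\wedge,\qquad\hat v=\hat w-\nb\times(g\hat b).
\]
Testing with $\beta$ and integrating by parts twice, we obtain
\[
\frac{\ud}{\ud t}\int\hat b\cdot\beta=\int\hat b\cdot\big(\rd_t\beta+g[\sB,\nb\times\beta]\big)-\int\hat w\cdot\big((\nb\times\beta)\times\sB\big)-\int[v,b]^\wedge\cdot\beta.
\]
Replacing $g$ by $g_0$ costs the last term in \eqref{eq:dual}. In the second integral we use $\nb\cdot\hat w=0$ and
\[
(\nb\times\beta)\times\sB=\sB\cdot\nb\beta+\beta_j\nb\sB^j-\nb(\sB\cdot\beta).
\]
For the third, the inequality $\nrm{\nb b}_{L^4}^2\lesssim\nrm b\nrm{\nb^2b}_{L^\infty}$ gives $\nrm{[v,b]}\lesssim N\nrm{(w,b)}$. Lemma~\ref{lem:diff} completes the proof.
\end{proof}

\subsection{Thin layers and one-dimensional wave packets}\label{ss:tools}
Let $\J(\alpha_1,\alpha_2)=(-\alpha_2,\alpha_1)$ and $k\wedge\alpha=\J k\cdot\alpha$. For a tangential field $\beta=(0,\alpha)$ we have $\nb\times\beta=(\rd_\theta\wedge\alpha,\J\rd_r\alpha)$, and therefore
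\begin{equation}\label{eq:Lcurl}
[\sB,\nb\times\beta]=\Big((\Omega\cdot\rd_\theta)(\rd_\theta\wedge\alpha),\ \J(\Omega\cdot\rd_\theta)\rd_r\alpha-(\rd_\theta\wedge\alpha)\Omega'\Big).
\end{equation}
Fix $\chi\in C_c^\infty(-a,a)$ equal to $1$ on $[-\frac a2,\frac a2]$, and let $\cI f=\chi(r)\int_{-a}^rf\,\ud r'$. The next lemma lets us ignore normal components in a thin layer.

\begin{lemma}\label{lem:layer}
Let $f\in C_c^\infty(\cD)$ be supported where $r$ lies in an interval of length $2\delta$ contained in $[-\frac a2,\frac a2]$. Then
\begin{equation}\label{eq:I}
\nrm{\cI f}+\nrm{\rd_r\cI f-f}\lesssim\delta^{1/2}\nrm f.
\end{equation}
If $F\in L^2(\cD)$ is divergence-free, then $|\int F^rf|\lesssim\delta^{1/2}\nrm F(\nrm f+\nrm{\rd_\theta f})$.
\end{lemma}
\begin{proof}
The first bound is the Cauchy--Schwarz inequality in $r$. The second follows from it and from $\int F\cdot\nb\cI f=0$, since $\cI$ commutes with $\rd_\theta$.
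\end{proof}

\begin{lemma}\label{lem:1d}
Let $S(y)$ be a real symmetric $2\times2$ matrix, bounded with all its derivatives. Let $\varphi\in C_c^\infty(\R)$ with $\nrm\varphi=1$, and let $\tau\ge1$. For each choice of sign there is a smooth $\mathbb C^2$-valued $f(\sigma,y)$, supported where $y\mp\sigma\in\operatorname{supp}\varphi$, such that uniformly in $\sigma$ and $\tau$,
\[
\nrm f_{L^2_y}=1+O(\tau^{-1}),\qquad\nrm{\rd_{\sigma,y}^jf}_{L^2_y}\lesssim_j\tau^j,\qquad\nrm{(\rd_\sigma+i\J\rd_y+iS)f}_{L^2_y}\lesssim\tau^{-1}.
\]
\end{lemma}
\begin{proof}
Choose orthonormal $e_\pm$ with $i\J e_\pm=\pm e_\pm$. Write $Se_+=m_1e_++m_2e_-$, and note that $m_1$ is real. For the upper sign take
\[
f=F\Big(e_++\frac{m_2}{2\tau}e_-\Big),\qquad F=\exp\Big(i\tau(y-\sigma)-i\int_0^ym_1\Big)\varphi(y-\sigma).
\]
The operator maps $Fe_+$ to $im_2Fe_-$, and it maps the second term to $-im_2Fe_-+O(\tau^{-1})$. For the lower sign take $\bar f(-\sigma,y)$.
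\end{proof}

We shall also use that $P\J P=\J$ for every symmetric $2\times2$ matrix $P$ with $\det P=1$.

\subsection{Proof of Theorem~\ref{thm:nec}}\label{ss:nec}
Suppose that $\cS_N^s$ contains the closed ball of radius $\varepsilon_0$ about $B_0$ in $\X^s_{\bar B}$. Let $(\gamma,\xi)(z)$ solve \eqref{eq:flow}, and let $z_0\ne z_1$. We prove that
\begin{equation}\label{eq:K}
|\xi(z_1)|\le C_s(N/\varepsilon_0)^{1/s}|\xi(z_0)|,
\end{equation}
where $C_s$ depends only on $s$.

\step{The chart}
Parametrize a small disc transverse to $B_0$ at $\gamma(0)$ by $(r,\theta_1)$, so that the flux form is $\ud r\wedge\ud\theta_1$. Let $\Psi(r,\theta_1,z)$ be the image of this point under the time $z$ flow of $B_0$, where $z=\theta_2$ ranges over an interval containing $z_0$ and $z_1$. This is a flux chart with $\Omega=(0,1)$. After a linear change of $(r,\theta_1)$ of determinant one, $\xi=\ud r$ along $\gamma$.

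\step{The wave packet}
Let $h(z)$ be the tangential $2\times2$ block of $g_0(0,0,z)$. Put $c=(\det h)^{1/2}$, $P=c^{-1/2}h^{1/2}$ and $y=\int_{z_0}^zc^{-1}\ud z'$. For $\alpha=Pf$ we have
\[
\rd_\sigma\alpha+ih\J\rd_z\alpha=P(\rd_\sigma+i\J\rd_y+iS)f,\qquad\int h^{-1}\alpha\cdot\bar\alpha\,\ud z=\int|f|^2\,\ud y,
\]
with $S=P\J\rd_yP$. Differentiating $P\J P=\J$ shows that $S$ is symmetric. Extend $S$ to $\R$, and take from Lemma~\ref{lem:1d} the packet that moves from $z_0$ to $z_1$ in the time $\sigma_*=|y(z_1)|$. We choose $\varphi$ supported close to $0$. With $\varphi_0\in C_c^\infty(-1,1)$ real and $\nrm{\varphi_0}=1$, set
\[
\psi=\lambda^{1/4}\rho^{-1/2}\varphi_0(\lambda^{1/2}r)\varphi_0(\theta_1/\rho)e^{i\lambda r},\qquad\beta=\big(0,\psi\alpha(\lambda t,z)\big),\qquad\tilde b=\big(0,\psi h^{-1}\alpha(\lambda t,z)\big)
\]
for $0\le t\le t_*=\sigma_*/\lambda$. Below, $o(1)$ is a quantity made arbitrarily small by choosing first $\tau$ large, then $\rho$ small, then $\lambda$ large. Constants in $O(\cdot)$ may depend on everything except $\lambda$. At the times $0$ and $t_*$ the supports are so small that $\Psi$ is injective on them, and the length $|\nb r|$ in $M$ is within a factor $2$ of $|\xi(z_0)|$ and $|\xi(z_1)|$, respectively.

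By \eqref{eq:Lcurl}, $[\sB,\nb\times\beta]=(0,i\lambda\psi\J\rd_z\alpha)+O(\lambda^{1/2})$ in $L^2$. Hence the tangential part of $\mathcal P\beta$ has norm at most
\[
C\lambda(\tau^{-1}+\rho\tau)+O(\lambda^{1/2})=o(1)\lambda.
\]
The normal part and its $\theta$-derivatives are $O(\lambda)$. By Lemma~\ref{lem:layer} with $\delta=\lambda^{-1/2}$, the normal part contributes $O(\lambda^{3/4})\nrm{\hat b}$ to $\int\hat b\cdot\mathcal P\beta$. The same lemma gives $\int\hat b\cdot(\beta-g_0\tilde b)=o(1)\nrm{\hat b}$, since the tangential part of $\beta-g_0\tilde b$ is $o(1)$. Integrating \eqref{eq:dual}, we find
\begin{equation}\label{eq:cons}
\int\hat b\cdot g_0\tilde b\,\Big|_{t=t_*}=\int\hat b\cdot g_0\tilde b\,\Big|_{t=0}+o(1)\nrm{b_0}.
\end{equation}
Also, $\int\overline{\tilde b}\cdot g_0\tilde b=1+o(1)$ at all times.

\step{Initial data}
Let
\[
b_0=\epsilon\Re\Psi_*\nb\times\big(0,\,i\lambda^{-1}\psi\J h^{-1}\alpha(0,z)\big).
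\]
This field is a curl, so it has mean zero, and $\hat b(0)=\epsilon(\Re\tilde b(0)+o(1))$. By the oscillation of $e^{2i\lambda r}$, we have $\nrm{b_0}\le\epsilon$, and the right-hand side of \eqref{eq:cons} is $\epsilon(\frac12+o(1))$. Each derivative of the amplitude of $b_0$ costs $O(\lambda^{1/2})$. So for large $\lambda$ we have $\nrm{b_0}_{H^s}\le C_s\epsilon(\lambda|\xi(z_0)|)^s$, first for integer $s$ and then by interpolation. Choose $\epsilon$ so that this bound equals $\varepsilon_0$.

\step{Conclusion}
Since $A(t_*)-A(0)=O(\lambda^{-1})$, identity \eqref{eq:cons} yields
\[
\Big|\int_M\big(b(t_*)\circ\Phi_{t_*}\big)\cdot\Psi_*\tilde b(t_*)\Big|\ge\frac\epsilon4.
\]
Integrate by parts once, using $e^{i\lambda r}=(i\lambda)^{-1}|\nb r|^{-2}\nb r\cdot\nb e^{i\lambda r}$. The terms in which the derivative misses $b\circ\Phi_{t_*}$ are $O(\lambda^{-1/2})\epsilon$. Moreover $\Phi_{t_*}$ has Lipschitz constant at most $2$ for large $\lambda$. Thus $\nrm{\nb b(t_*)}\ge c_0\epsilon\lambda|\xi(z_1)|$ with an absolute constant $c_0$. As $\nrm{b(t_*)}\le2\epsilon$, interpolation gives
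\[
2N\ge\nrm{b(t_*)}_{H^s}\ge c_s\epsilon(\lambda|\xi(z_1)|)^s.
\]
By the choice of $\epsilon$, this is \eqref{eq:K}.\hfill\qedsymbol

\subsection{Degenerating wave packets at a resonant torus}\label{ss:shell}
A \emph{sheared shell} of $B_0$ is an injective flux chart with $\Sigma=\T^2$ and $\Omega\wedge\Omega'\ne0$ on $[-a,a]$. Nothing is assumed about its shape in $M$.

\begin{proposition}\label{prop:shell}
Suppose that $B_0\in\X^\infty$ has a sheared shell. Then there are fields $b_0^{(n)}\to0$ in $H^\infty$, each the curl of a smooth field supported in the shell, with the following property. If $B_0\in\cS_N$, then $B_0+b_0^{(n)}\notin\cS_N$ for all large $n$.
\end{proposition}
\begin{proof}
The direction of $\Omega(r)$ is strictly monotone in $r$. So there are primitive $k\in\Z^2$ with $\lambda=|k|$ arbitrarily large, and $|r_k|\le\frac a4$, such that $k\cdot\Omega(r_k)=0$. Replacing $k$ by $-k$ if necessary, we have $\kappa:=k\cdot\Omega'(r_k)\simeq\lambda$. Set
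\[
\varrho=r-r_k,\qquad\tau=\lambda^{1/3},\qquad\delta=\lambda^{-12},\qquad t_*=\lambda^{-3/4},\qquad\epsilon=\exp(-\lambda^{1/8}).
\]
Implicit constants do not depend on $k$, and $O(\cdot)$ refers to the $L^2$ norm.

\step{Averaging the metric}
Let $h(\theta)$ be the tangential block of $g_0(r_k,\theta)$, and let $H$ be the mean of $h^{-1}$ over $\T^2$. For $n\in\Z^2\setminus\Z k$,
\[
|n\cdot\Omega(r_k)|=|\Omega(r_k)|\,|k\wedge n|/\lambda\gtrsim\lambda^{-1}.
\]
The Fourier coefficients of $h^{-1}$ decay rapidly, uniformly in $k$. Collecting the nonzero modes in $\Z k$ into a remainder $R$, we obtain
\begin{equation}\label{eq:cohom}
h^{-1}=H+\Omega(r_k)\cdot\rd_\theta Q+R,\qquad\nrm Q_{C^2}\lesssim\lambda,\qquad\nrm R_{L^\infty}\lesssim\lambda^{-2}.
\end{equation}

\step{The averaged equation}
For $\mathbb C^2$-valued $\alpha(t,\varrho)$ define
\[
\mathcal A\alpha=i\kappa\J\varrho\rd_\varrho\alpha-i(k\wedge\alpha)\Omega'(r_k).
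\]
The matrix $\Omega'(r_k)(\J k)^\top$ has antisymmetric part $-\frac\kappa2\J$. Hence $\mathcal A=i\kappa\big(\J(\varrho\rd_\varrho+\frac12)+S_0\big)$, where $S_0$ is constant, real, symmetric and bounded uniformly in $k$. Let $c=(\det H)^{-1/2}$ and $P=c^{-1/2}H^{-1/2}$. For $\varrho>0$ put
\[
\alpha=\varrho^{-1/2}Pf\big(c\kappa t,\log(\varrho/\delta)\big),
\]
and let $\alpha=0$ for $\varrho\le0$. Then
\[
\rd_t\alpha+H^{-1}\mathcal A\alpha=c\kappa\varrho^{-1/2}P\,(\rd_\sigma+i\J\rd_y+iPS_0P)f.
\]
Take for $f$ the left-moving packet of Lemma~\ref{lem:1d}, with $\varphi$ supported in $(-1,0)$. Then $\alpha(t)$ is supported in $0<\varrho\le\delta e^{-c\kappa t}$, and
\begin{equation}\label{eq:alpha}
\nrm\alpha\simeq1,\qquad\nrm{\rd_t^j(\varrho\rd_\varrho)^l\alpha}\lesssim\lambda^j\tau^{j+l},\qquad\nrm{H\rd_t\alpha+\mathcal A\alpha}\lesssim\lambda^{2/3}.
\end{equation}

\step{The test field}
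Let $\beta=\beta^0+\beta^1$, where
\[
\beta^0=\big(0,\,e^{ik\cdot\theta}\alpha\big),\qquad\beta^1=\big(0,\,e^{ik\cdot\theta}\J Q\,\cI\rd_t\alpha\big).
\]
By \eqref{eq:I}, \eqref{eq:cohom} and \eqref{eq:alpha}, each of $\beta^1$, $\rd_t\beta^1$, $\rd_\theta\beta^1$, $\rd_\theta^2\beta^1$ is $O(\lambda^5\delta^{1/2})=O(\lambda^{-1})$. On the support of $\alpha$ we have $|k\cdot\Omega-\kappa\varrho|\lesssim\lambda\delta\varrho$, and $\Omega,\Omega'$ differ from their values at $r_k$ by at most $C\delta$. In particular $\nrm\beta+\nrm{\sB\cdot\nb\beta}\lesssim1$. Moreover, \eqref{eq:Lcurl} and \eqref{eq:I} give
\begin{align*}
[\sB,\nb\times\beta^0]&=\big(0,\,e^{ik\cdot\theta}\mathcal A\alpha\big)+O(\lambda^{-1}),\\
[\sB,\nb\times\beta^1]&=\big(0,\,-e^{ik\cdot\theta}(\Omega(r_k)\cdot\rd_\theta Q)\rd_t\alpha\big)+O(\lambda^{-1}).
\end{align*}
Adding these and using \eqref{eq:cohom} and \eqref{eq:alpha}, we get
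\[
[\sB,\nb\times\beta]=\big(0,\,-e^{ik\cdot\theta}h^{-1}\rd_t\alpha\big)+O(\lambda^{2/3})=O(\lambda^{4/3}).
\]
After multiplication by $g_0$, the tangential part of the main term cancels $\rd_t\beta^0$ up to $O(\delta\lambda^{4/3})$. Its normal part $f_1$ is supported in $0<\varrho\le\delta$ and satisfies $\nrm{f_1}+\nrm{\rd_\theta f_1}\lesssim\lambda^{7/3}$. Thus $\mathcal P\beta=(f_1,0)+O(\lambda^{2/3})$, and Lemma~\ref{lem:layer} gives
\begin{equation}\label{eq:err}
\Big|\int F\cdot\mathcal P\beta\Big|\lesssim\lambda^{2/3}\nrm F\qquad\text{whenever }\nb\cdot F=0.
\end{equation}

\step{Initial data and conclusion}
Let
\[
b_0=\epsilon\Re\Psi_*\nb\times\big(0,\,-e^{ik\cdot\theta}\J\,\cI\alpha(0)\big).
\]
Each $C^m$ norm of $b_0/\epsilon$ grows at most polynomially in $\lambda$, so $b_0\to0$ in $H^\infty$ as $\lambda\to\infty$. By \eqref{eq:I}, $\hat b(0)=\epsilon\Re\beta^0(0)+O(\epsilon\lambda^{-1})$. Hence $\nrm{b_0}\lesssim\epsilon$ and $|\int\hat b(0)\cdot\beta(0)|\gtrsim\epsilon$.

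Suppose that $B_0$ and $B_0+b_0$ both lie in $\cS_N$, and that $t_*\le\frac1N$. By \eqref{eq:dual} and \eqref{eq:err}, the change of $\int\hat b\cdot\beta$ over $[0,t_*]$ is at most
\[
C\epsilon\big(\lambda^{2/3}t_*+\lambda^{4/3}t_*^2\big)\lesssim\epsilon\lambda^{-1/12}.
\]
The contribution of $\beta^1(t_*)$ is at most $C\epsilon\lambda^{-1}$. So for large $\lambda$, by the support property of $\alpha$,
\[
\exp(-\lambda^{1/8})=\epsilon\lesssim\Big|\int\hat b(t_*)\cdot\beta^0(t_*)\Big|\lesssim N\nrm{\beta^0(t_*)}_{L^1}\lesssim e^{-c\kappa t_*/2}.
\]
Since $c\kappa t_*\simeq\lambda^{1/4}$, this fails when $\lambda$ is large.
\end{proof}

\section{Wellposedness under an invariant transverse metric}\label{sec:well}
We prove Theorem~\ref{thm:suff}. Section~\ref{ss:energy} defines a modified energy for the resistive problem, Section~\ref{ss:est} bounds it uniformly in the resistivity, and Section~\ref{ss:limit} passes to the limit.

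\subsection{The modified energy}\label{ss:energy}
For $0<\eta\le1$, replace the induction equation by
\begin{equation}\label{eq:res}
\rd_tB+[V,B]=\eta\Delta B,
\end{equation}
and write $U=(u,B)$. Smooth data have a smooth solution, which persists as long as $\nrm U_{H^3}$ is bounded. This is the local theory of \cite{CDL}. On $\T^3$ it follows by Galerkin approximation from the same estimate,
\[
\tfrac{\ud}{\ud t}\nrm U_{H^m}^2+\eta\nrm{\nb B}_{H^m}^2\le C_{m,\eta}\big(1+\nrm{\nb U}_{L^\infty}^2\big)\nrm U_{H^m}^2.
\]

Put $x^0=t$. For $I=(\mu_1,\dots,\mu_m)\in\{0,1,2,3\}^m$ write $|I|=m$ and $\rd_I=\rd_{\mu_1}\cdots\rd_{\mu_m}$. Set
\[
u_I=\rd_Iu,\qquad b_I=\rd_IB,\qquad j_I=\nb\times b_I,\qquad E_m=\sum_{|I|\le m}\nrm{\rd_IU}^2,\qquad Q_m^2=\sum_{|I|=m}\nrm{\nb b_I}^2.
\]
For $m\ge6$ the equations bound $E_m(0)$ in terms of $\nrm{U(0)}_{H^{2m}}$, uniformly in $\eta$.

Assume that $E_6\le\Lambda_1$ on $[0,T]$, with $T\le1$. Then all space-time derivatives of $U$ of order at most $4$ are bounded. Let $\Phi_t$ be the flow of $V$, and put $G=(\Phi_t)_*G_0$ and $Y=(\Phi_t)_*Y_0$. These are bounded in $C^1_{t,x}$. By \eqref{eq:res},
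\[
\Phi_t^*B=B_0+\eta\int_0^t\Phi_{t'}^*\Delta B\,\ud t'=B_0+O_{C^1}(\eta).
\]
Pushing \eqref{eq:G} forward, we get $\cL_BG=B\otimes Y+Y\otimes B+O_{L^\infty}(\eta)$.

Regard $B,Y,G$ as tensors on space-time with vanishing time components. Let
\[
Z=\rd_t+V\cdot\nb,\qquad\mathbf G=Z\otimes Z+G.
\]
Then $\mathbf G$ is positive definite on space-time. Since $\cL_BZ=-\eta\Delta B$, the space-time Lie derivative satisfies
\begin{equation}\label{eq:LG}
\cL_B\mathbf G=B\otimes Y+Y\otimes B+O_{L^\infty}(\eta).
\end{equation}
For $I=(\mu_l)$ and $J=(\mu'_l)$ of length $m$ let $W^{IJ}=\prod_l\mathbf G^{\mu_l\mu'_l}$. Summing over repeated indices, define
\[
\mathcal E_m=E_{m-1}+\int W^{IJ}(u_I\cdot u_J+b_I\cdot b_J).
\]
Then $\mathcal E_m\simeq E_m$, with constants depending only on $m$ and the sup norms of $V$, $G$ and $G^{-1}$.

\subsection{Modified energy estimate}\label{ss:est}
\begin{proposition}\label{prop:energy}
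For $m\ge6$ we have $\frac{\ud}{\ud t}\mathcal E_m\le C\mathcal E_m$ on $[0,T]$. The constant depends on $m,\nu,\Lambda$ and $\sup_{[0,T]}E_{\max\{6,m-1\}}$, but not on $\eta$.
\end{proposition}
\begin{proof}
Write $D=B\cdot\nb$. Call a term \emph{acceptable} if it is $O(E_m+\eta Q_mE_m^{1/2})$. Clearly $\frac{\ud}{\ud t}E_{m-1}$ is acceptable.

\step{The differentiated equations}
Suppose that $|I_1|,|I_2|\le m$ and $|I_1|+|I_2|\le m+2$. The shorter index has length at most $\lfloor m/2\rfloor+1$, and $\lfloor m/2\rfloor+3\le\max\{6,m-1\}$. So Sobolev embedding gives $\nrm{\rd_{I_1}U\,\rd_{I_2}U}\lesssim E_m^{1/2}$. Consequently, for $|I|=m$,
\begin{align}
Zb_I-Du_I+[B,j_I]+\Gamma_I^Kj_K-\eta\Delta b_I&=O_{L^2}(E_m^{1/2}),\label{eq:bI}\\
(\rd_t+u\cdot\nb)u_I-Db_I-\nu\Delta u_I&=O_{L^2}(E_m^{1/2}).\label{eq:uI}
\end{align}
Here $\Gamma_I^Kj_K=\sum_l\rd_{\mu_l}B^\sigma j_{I(l,\sigma)}$, where $I(l,\sigma)$ is $I$ with $\mu_l$ replaced by $\sigma$. The pressure is included in the right-hand side of \eqref{eq:uI}. This is allowed because $\nb p=-\nb\Delta^{-1}\nb\cdot(u\cdot\nb u-B\cdot\nb B)$, and $\nb\cdot(u\cdot\nb u_I)=\nb\cdot(u_I\cdot\nb u)$, and likewise for $B$.

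\step{A gain in the direction of the field}
Let $|I'|=m-1$. Applying $\rd_{I'}$ to \eqref{eq:res} gives $Dj_{I'}=\eta\Delta b_{I'}+O_{L^2}(E_m^{1/2})$, because $E_m$ controls $\rd_tb_{I'}$. Up to errors $O_{L^2}(E_m^{1/2})$, the field $Db_{I'}$ has curl $Dj_{I'}$ and divergence zero. Therefore
\begin{equation}\label{eq:gain}
\nrm{Db_{I'}}_{H^1}+\nrm{D\nb b_{I'}}\lesssim E_m^{1/2}+\eta Q_m\qquad(|I'|=m-1).
\end{equation}

\step{The terms other than the Hall term}
Multiply \eqref{eq:bI} by $W^{IJ}b_J$ and \eqref{eq:uI} by $W^{IJ}u_J$, add, and integrate. Since $W$ is symmetric and bounded in $C^1_{t,x}$, the transport terms and the term with $\rd_tW$ are acceptable. So is
\[
\int W^{IJ}(b_J\cdot Du_I+u_J\cdot Db_I)=-\int(DW^{IJ})\,b_J\cdot u_I.
\]
The resistive term contributes at most $-c\eta Q_m^2$ plus an acceptable term to $\frac{\ud}{\ud t}\mathcal E_m$. By Young's inequality the viscous term contributes at most $CE_m$. The same inequality absorbs $\eta Q_mE_m^{1/2}$ into $c\eta Q_m^2+CE_m$. It remains to show that
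\[
\mathcal H=\int W^{IJ}b_J\cdot[B,j_I]+\int W^{IJ}\Gamma_I^K\,b_J\cdot j_K=:\mathcal H_1+\mathcal H_2
\]
is acceptable.

\step{The Hall term}
Let $LF=DF+F_i\nb B^i$ be the Lie derivative on $1$-forms. Then $\nb\times LF=[B,\nb\times F]$, and $-L$ is the adjoint of $[B,\cdot\,]$. These two facts give two expressions for $\mathcal H_1$:
\begin{align*}
\mathcal H_1&=\int(\nb W^{IJ}\times b_J)\cdot Lb_I+\int W^{IJ}j_J\cdot Lb_I,\\
\mathcal H_1&=-\int(DW^{IJ})\,b_J\cdot j_I-\int W^{IJ}Lb_J\cdot j_I.
\end{align*}
By the symmetry of $W$, their sum is
\begin{equation}\label{eq:H1}
2\mathcal H_1=-\int(DW^{IJ})\,b_J\cdot j_I+\int(\nb W^{IJ}\times b_J)\cdot Lb_I.
\end{equation}
We claim that the last integral is acceptable. If $I$ contains a spatial index, this follows from \eqref{eq:gain}. If $I=(0,\dots,0)$, then $W^{IJ}$ is a product of components of $Z$. It is constant when $J=I$. Otherwise it is bounded in $C^2$ and $J$ contains a spatial index, so we integrate $D$ by parts and apply \eqref{eq:gain} to $Db_J$.

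For any function $a$ bounded in $C^1$, we have $\int a\,(b_J\cdot j_K-b_K\cdot j_J)=O(E_m)$. So the coefficient in $\mathcal H_2$ may be symmetrized in $(J,K)$. Combining this with \eqref{eq:H1}, we find that up to acceptable terms
\[
\mathcal H=-\frac12\int\big(DW^{IJ}-W^{KJ}\Gamma_K^I-W^{IK}\Gamma_K^J\big)\,b_J\cdot j_I.
\]
The expression in parentheses is
\[
(\cL_BW)^{IJ}=\sum_l(\cL_B\mathbf G)^{\mu_l\mu'_l}\prod_{l'\ne l}\mathbf G^{\mu_{l'}\mu'_{l'}}.
\]
Insert \eqref{eq:LG}. The error $O(\eta)$ contributes $O(\eta Q_mE_m^{1/2})$. In the other two terms, $B$ is contracted with an index of $I$ or of $J$. They are therefore sums of integrals
\[
\int a\,b_J\cdot Dj_{I'}\qquad\text{and}\qquad\int a\,Db_{J'}\cdot j_I=\int\nb\times(a\,Db_{J'})\cdot b_I,
\]
with $|I'|=|J'|=m-1$ and $a$ bounded in $C^1$. Both are acceptable by \eqref{eq:gain}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:suff}}\label{ss:limit}
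As long as $E_6\le\Lambda_1$, the tensors $V$ and $G$ differ from their initial values by at most $C(\Lambda,\Lambda_1)t$ in sup norm. So for $T$ small in terms of $\Lambda$ and $\Lambda_1$, the constants in $\mathcal E_6\simeq E_6$ depend only on $\Lambda$. Proposition~\ref{prop:energy} then gives
\[
E_6(t)\le C_0(\Lambda,\nu)\,e^{C(\Lambda,\Lambda_1,\nu)t}.
\]
Take $\Lambda_1=4C_0$ and then $T$ small. By continuity, the resistive solution exists on $[0,T]$ with $E_6\le\Lambda_1$, for every $\eta$. Induction on $m$ in Proposition~\ref{prop:energy} bounds each $E_m$ on the same interval, in terms of $m,\nu,\Lambda$ and $\nrm{U(0)}_{H^{2m}}$.

Thus the resistive solutions are precompact in $C^\infty([0,T]\times\T^3)$. Any limit point as $\eta\to0$ solves \eqref{eq:hall} and obeys the same bounds. By Lemma~\ref{lem:diff} there is only one limit point.\hfill\qedsymbol

\section{Dynamics of the field lines}\label{sec:dyn}
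We first show how to produce sheared shells, and then prove Theorems~\ref{thm:smooth}, \ref{thm:generic} and~\ref{thm:dioph} in that order. In this section all fields are smooth and divergence-free. A \emph{perturbation} is the addition of the curl of a compactly supported smooth field, so it preserves the mean.

\subsection{Closed field lines and the proof of Theorem~\ref{thm:smooth}}
The following lemma is an application of the classical Birkhoff normal form.

\begin{lemma}\label{lem:birk}
If $B$ has a nonhyperbolic closed field line, then there are perturbations of $B$, arbitrarily small in $C^\infty$, that have both an elliptic closed field line and a sheared shell.
\end{lemma}
\begin{proof}
Take a volume-preserving flow box at a point of the line, in which $B=\rd_z$. Add the curl of $\zeta q\,\ud z$, where $q$ is a small quadratic form in the transverse variables and $\zeta$ is a product cutoff. This keeps the line closed and multiplies its linearized return map by an arbitrary element of $SL_2(\R)$ near the identity. We may therefore assume that this map is conjugate to an irrational rotation.

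By Floquet theory there are coordinates $(w,\vartheta)\in\R^2\times\T$ near the line in which
\[
B=\omega_1\rd_\varphi+\omega_2\rd_\vartheta+O(|w|)\rd_\vartheta+O(|w|^2)\rd_w,\qquad\omega_2\ne0,\quad\omega_1/\omega_2\notin\mathbb Q,
\]
where $\varphi$ is the polar angle of $w$. The volume density $\mathsf m$ is constant on $w=0$, and we normalize it to be $1$ there. Replacing $w_1$ by $\int_0^{w_1}\mathsf m\,\ud w_1'$ makes the density identically $1$ and preserves the form of $B$.

Say that a field has degree $j$ if its $\vartheta$-component and its $w$-components are homogeneous polynomials in $w$ of degrees $j$ and $j+1$, respectively. Brackets add degrees. In the Taylor expansion $B\sim\sum_{j\ge0}B_{(j)}$ each term is divergence-free, and $B_{(0)}=\omega_1\rd_\varphi+\omega_2\rd_\vartheta$.

Expand $B_{(j)}$ into Fourier modes $n\in\Z^2$ for the action of $\T^2$ by translation in $(\varphi,\vartheta)$. The modes are divergence-free, only $|n_1|\le j+2$ occurs, and $[B_{(0)},\cdot\,]$ acts on the mode $n$ by $in\cdot\omega$. These numbers are bounded away from $0$ for $n\ne0$. So there is a divergence-free $Z_j$ of degree $j$ such that $[B_{(0)},Z_j]$ is the noninvariant part of $B_{(j)}$. Pulling back by the time one map of $Z_j$ removes this part, preserves volume, and leaves lower degrees unchanged.

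Given $l\ge1$, finitely many such steps yield $B=B^{\rm inv}+F$. Here $B^{\rm inv}$ is $\T^2$-invariant, $F=O(|w|^{l+1})$, and both are divergence-free. With $r=|w|^2/2$ the volume form is $\ud r\,\ud\varphi\,\ud\vartheta$. The $r$-component of $B^{\rm inv}$ is therefore constant, and hence zero. Thus $B^{\rm inv}=\Omega_1(r)\rd_\varphi+\Omega_2(r)\rd_\vartheta$.

The homotopy formula for the retraction $w\mapsto tw$ gives $F=\nb\times\mathsf A$ with $\mathsf A=O(|w|^{l+2})$. Subtract $\nb\times(\zeta(w/\varepsilon)\mathsf A)$, where $\zeta$ is a cutoff equal to $1$ near $0$. This perturbation is $O(\varepsilon)$ in $C^l$, and it makes $B=B^{\rm inv}$ near the line. Finally add $\varepsilon'\zeta(r)r\rd_\varphi$, which is the curl of a compactly supported form $a(r)\,\ud\vartheta$. This changes $(\Omega\wedge\Omega')(0)$ by $-\varepsilon'\omega_2$, so we can make that number nonzero. A short interval of small $r>0$ is then a sheared shell, and the line $w=0$ is still elliptic. Since $l$ is arbitrary, the lemma follows.
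\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Elliptic closed lines persist under $C^1$ small changes of the field, so $\mathcal O$ is open. Each $\cS_N\cap\X$ is closed by Lemma~\ref{lem:diff}. By Lemma~\ref{lem:birk}, fields with a sheared shell are dense in $\mathcal O$. By Proposition~\ref{prop:shell}, none of them is an interior point of $\cS_N\cap\X$. Hence $\bigcup_N\cS_N\cap\mathcal O$ is meager.

On $\R^3$, compactly supported fields are dense in $\X^\infty$. To such a field add a small multiple of a distant translate of $\zeta(|x|)\,e_3\times x$, with $\zeta$ a cutoff equal to $1$ near $0$. The sum has nonhyperbolic closed lines, so it lies in the closure of $\mathcal O$ by Lemma~\ref{lem:birk}.
\end{proof}

\subsection{Density of unbounded shear and the proof of Theorem~\ref{thm:generic}}
We use a standard consequence of Brouwer's plane translation theorem \cite{Br}: an orientation-preserving homeomorphism of the plane with a relatively compact orbit has a fixed point.

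\begin{lemma}\label{lem:closed}
If $B$ on $\T^3$ has no zeros, has bounded shear and has rational mean, then it has a nonhyperbolic closed field line.
\end{lemma}
\begin{proof}
Let the mean be a positive multiple of $v\in\Z^3$. Lift $B$ to $\R^3$ and let $\phi_\sigma$ be its flow.

\step{Field lines stay close to one another}
For a vector $e$ write $\nb\phi_\sigma e=e^\perp+aB$ with $e^\perp\perp B$. By duality, bounded shear gives $|e^\perp|\le K|e|$. The derivative $\dot a$ is a linear function of $\nb\phi_\sigma e$, with bounded coefficients, that vanishes on $B$. So $|\dot a|\lesssim|e|$ and $|a|\lesssim(1+|\sigma|)|e|$.

Given points $p,q$ and $\sigma_0\in\R$, put $e=p-q$ and $q_t=q+te$. Solve $\frac{\ud\sigma}{\ud t}=-a(\sigma,q_t)$ on $[0,1]$ with $\sigma(0)=\sigma_0$; the linear bound on $a$ makes this possible. The curve $\phi_{\sigma(t)}(q_t)$ has speed at most $K|e|$. Hence $\sigma_1=\sigma(1)$ satisfies
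\begin{equation}\label{eq:shadow}
|\phi_{\sigma_0}(q)-\phi_{\sigma_1}(p)|\le K|p-q|.
\end{equation}
By Gronwall's inequality, $\sigma_1\simeq\sigma_0$ for large positive $\sigma_0$, uniformly for bounded $|p-q|$.

\step{A global section}
By the ergodic theorem, $\rho(q)=\lim_{\sigma\to+\infty}\phi_\sigma(q)/\sigma$ exists almost everywhere, and its average is the mean of $B$. Fix $p$ with $\rho(p)\cdot v>0$. By \eqref{eq:shadow}, each $\rho(q)$ is a positive multiple of $\rho(p)$. So $\rho(p)$ is a positive multiple of $v$. By \eqref{eq:shadow} and periodicity, there is also $S>0$ with $(\phi_S(q)-q)\cdot v\ge1$ for all $q$. The function
\[
F(q)=\frac1S\int_0^S\phi_\sigma(q)\cdot v\,\ud\sigma
\]
then satisfies $B\cdot\nb F\ge1/S$ and $F(q)=q\cdot v+O(1)$. So every field line meets the surface $\Pi=F^{-1}(0)$ exactly once, and $\R^3\cong\Pi\times\R$. Being a contractible surface, $\Pi$ is homeomorphic to the plane. Translation by $2\pi v$ permutes the field lines and preserves the flux form. It therefore induces an orientation-preserving homeomorphism $\mathcal T$ of $\Pi$.

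\step{A fixed point}
Let $\gamma$ be the field line through $p$, and let $\Gamma(t)$ be its point with $F=t$. The curve $\Gamma$ is Lipschitz. Given $t,t'$, choose $n\in2\pi\Z^3$ with $\Gamma(t)-n=O(1)$. The field line $\gamma-n$ passes within $O(1)$ of $p$. By \eqref{eq:shadow} it also passes within $O(1)$ of $\Gamma(t')$, say at $\Gamma(t'')-n$. Taking the scalar product with $v$ gives $t''=t+t'+O(1)$. Hence
\[
\Gamma(t+t')=\Gamma(t)+\Gamma(t')+O(1),
\]
uniformly in $t,t'$. It follows that $\Gamma$ stays within a bounded distance of the linear map $t\mapsto\lim_j2^{-j}\Gamma(2^jt)$. The image of this map is $\R\rho(p)=\R v$.

Thus all the lines $\gamma+2\pi jv$, $j\in\Z$, meet a fixed ball. So $\mathcal T$ has a relatively compact orbit, and hence a fixed point. The corresponding field line is closed in $\T^3$. It is nonhyperbolic because the shear is bounded.
\end{proof}

\begin{lemma}\label{lem:dense}
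If $\bar B$ is rational, then the fields without bounded shear are dense in $\X^\infty_{\bar B}$.
\end{lemma}
\begin{proof}
Let $B\in\X^\infty_{\bar B}$ have bounded shear. If $B$ has no zeros, Lemmas~\ref{lem:closed} and~\ref{lem:birk} give small perturbations with a sheared shell. In the shell, a covector $\xi=(\xi_r,k)$ with $k\ne0$ and $k\cdot\Omega=0$ satisfies $\dot\xi_r=-k\cdot\Omega'\ne0$, a constant. So the shear is unbounded.

If $B(x_0)=0$, make a small perturbation that keeps this zero and makes $\nb B(x_0)$ invertible. An invertible traceless real $3\times3$ matrix has no imaginary eigenvalues. So by the stable manifold theorem there is a nonconstant field line $\gamma$ along which $|B|\to0$. Take two solutions $\xi_1,\xi_2$ of \eqref{eq:flow} on $\gamma$ that are orthonormal at $\sigma_0$. Since $\nb\cdot B=0$, the vector $\xi_1\times\xi_2$ solves the same linear equation as $B(\gamma)$, and so it equals $\pm B(\gamma)/|B(\gamma(\sigma_0))|$. Bounded shear would give $|B(\gamma(0))|\le K^2|B(\gamma(\sigma_0))|$ for all $\sigma_0$, which is false.
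\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For rational $\bar B$, smooth fields without bounded shear are dense in $\X^s_{\bar B}$ by Lemma~\ref{lem:dense}. They are also dense in $\X^s$, because rational vectors are dense in $\R^3$. By Theorem~\ref{thm:nec}, the closed sets $\cS_N^s$ therefore have empty interior in either space. Their union is the set of data that have a solution.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dioph}}

\step{Diophantine mean}
We use the theorem of Arnold and Moser on vector fields on the torus, in its differentiable version \cite{Ar,Mo}. It states that if $\bar B$ is Diophantine, there are $l\in\mathbb N$ and $\varepsilon>0$ with the following property. For each smooth vector field $B_0$ with $\nrm{B_0-\bar B}_{C^l}<\varepsilon$, there are $\mu\in\R^3$ and a diffeomorphism $\Theta$ of $\T^3$ such that
\[
\nrm{\Theta-\mathrm{id}}_{C^2}\le\tfrac12,\qquad B_0-\mu=\Theta_*\bar B.
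\]
For $B_0\in\X^\infty_{\bar B}$ the constant $\mu$ vanishes, by an argument going back to Herman \cite{He}. Indeed, the flow of $B_0-\mu$ preserves volume and all its orbits have asymptotic velocity $\bar B$. By the ergodic theorem its mean $\bar B-\mu$ equals $\bar B$.

So \eqref{eq:G} holds with $G_0=\Theta_*(\sum_ie_i\otimes e_i)$ and $Y_0=0$. The norms $\nrm{G_0}_{C^1}$ and $\nrm{G_0^{-1}}_{C^0}$ are bounded uniformly in $B_0$. Theorem~\ref{thm:suff} gives existence, with a locally uniform time and locally uniform bounds in every $H^m$. Interpolating these bounds with Lemma~\ref{lem:diff} gives continuous dependence.

\step{Non-Diophantine mean}
By Theorem~\ref{thm:smooth} and Lemma~\ref{lem:birk}, it suffices to approximate $\bar B$ in each $C^l$ norm by fields in $\X^\infty_{\bar B}$ that have a nonhyperbolic closed line.

Fix $l$ and let $n=l(l+2)+1$. Since $\bar B$ is not Diophantine, there are arbitrarily large $R$ and $k\in\Z^3\setminus\{0\}$ with $|k|\le R$ and $|k\cdot\bar B|\le R^{-n}$. Write $\bar B=B'+B''$ with $B'\perp k$ and $B''\parallel k$, so that $|B''|\le R^{-n}$. The integer vectors $k\times e_i$ span $k^\perp$ and have length at most $R$. So with $Q=R^{l+2}$ there is a nonzero $v\in\Z^3\cap k^\perp$ such that $|v/Q-B'|\le3R/Q$. The field
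\[
B_1=\bar B+(v/Q-B')\cos(k\cdot x)
\]
lies in $\X^\infty_{\bar B}$, and $\nrm{B_1-\bar B}_{C^l}\lesssim R^{-1}$. On the closed curve $\gamma=\R v\subset\T^3$ we have $B_1=v/Q+B''$ and $\nb B_1=0$.

The curve $\gamma$ has an embedded tubular neighborhood of radius $\rho=1/|v|\gtrsim R^{-l-2}$. Since $B''\perp v$, in this tube $B''=\nb\times(\ell\,v/|v|)$, where $\ell$ is a linear function of the transverse coordinates with $|\nb\ell|=|B''|$. Let $\zeta_\rho$ be a cutoff to the tube, equal to $1$ near $\gamma$, and put
\[
B_2=B_1-\nb\times(\zeta_\rho\,\ell\,v/|v|).
\]
Then $\nrm{B_2-B_1}_{C^l}\lesssim R^{-n}\rho^{-l}\lesssim R^{-1}$. On $\gamma$ we have $B_2=v/Q$ and $\nb B_2=0$. So $\gamma$ is a closed field line of $B_2$ whose linearized return map is the identity.

\step{Rational mean}
We show that every $B\in\X^\infty_{\bar B}$ that is $C^1$ close to $\bar B$ has a nonhyperbolic closed line. By Lemma~\ref{lem:birk}, the open set $\mathcal O$ is then dense in a neighborhood of $\bar B$, and Theorem~\ref{thm:smooth} finishes the proof.

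The claim concerns only the field lines. So after applying an element of $SL_3(\Z)$ and rescaling, we may assume $\bar B=e_3$. The return map $F$ to $\{x^3=0\}$ is $C^1$ close to the identity and preserves the area form $B^3\,\ud x^1\ud x^2$. Its lift has zero mean displacement, since
\[
\int_{\T^2}(F(x)-x)\,B^3\,\ud x^1\ud x^2=\int_{\T^3}(B^1,B^2)=0.
\]
By the Conley--Zehnder theorem \cite{CZ}, an area-preserving diffeomorphism of $\T^2$ that is isotopic to the identity and has zero mean displacement has a fixed point. The eigenvalues of $\nb F$ are close to $1$, so each hyperbolic fixed point has index $-1$. The Lefschetz number of $F$ is $0$, so the fixed points cannot all be hyperbolic.\hfill\qedsymbol

\begin{thebibliography}{99}
\bibitem{Ar} V.~I. Arnold, Small denominators I. Mappings of the circle onto itself, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 25 (1961).
\bibitem{Br} L.~E.~J. Brouwer, Beweis des ebenen Translationssatzes, \emph{Math. Ann.} 72 (1912).
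\bibitem{CDL} D.~Chae, P.~Degond and J.-G. Liu, Well-posedness for Hall-magnetohydrodynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
\bibitem{CZZ} W.~Chen, Z.~Zhang and J.~Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022).
\bibitem{CZ} C.~Conley and E.~Zehnder, The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I. Arnold, \emph{Invent. Math.} 73 (1983).
\bibitem{He} M.~R. Herman, Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies, \emph{C. R. Acad. Sci. Paris S\'er. I} 312 (1991).
\bibitem{JO1} I.-J. Jeong and S.-J. Oh, On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions, \emph{Ann. PDE} 8 (2022); arXiv:1902.02025.
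\bibitem{JO2} I.-J. Jeong and S.-J. Oh, Illposedness for dispersive equations: Degenerate dispersion and Takeuchi--Mizohata condition, arXiv preprint, August 2023.
\bibitem{JO3} I.-J. Jeong and S.-J. Oh, Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field, arXiv:2402.06278.
\bibitem{JO4} I.-J. Jeong and S.-J. Oh, On illposedness of the Hall and electron magnetohydrodynamic equations without resistivity on the whole space, arXiv:2404.13790.
\bibitem{Mz} S.~Mizohata, \emph{On the Cauchy Problem}, Academic Press, 1985.
\bibitem{Mo} J.~Moser, A rapidly convergent iteration method and non-linear differential equations II, \emph{Ann. Scuola Norm. Sup. Pisa} (3) 20 (1966).
\bibitem{Ta} J.~Takeuchi, On the Cauchy problem for some non-Kowalewskian equations with distinct characteristic roots, \emph{J. Math. Kyoto Univ.} 20 (1980).
\bibitem{YZ} X.~Yang and H.~Zhu, Half strong ill-posedness of $2\frac12$D electron magnetohydrodynamics with fractional resistivity, arXiv:2603.20477.
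\bibitem{Zh} H.~Zhu, Low regularity norm inflation of axisymmetric Hall magnetohydrodynamics in Sobolev space, arXiv:2608.06730.
\end{thebibliography}

\end{document}
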